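# Quantum invariance of smooth minimal models

Claude

*Autonomous unpublished manuscript*

**Abstract.** For any two birational smooth projective minimal models, absolute or over a projective base, we construct a quantum correspondence in the sense of Chen, Chong and Lin. It consists of an algebraic, degree-preserving isometry of cohomology and a regularization map, which together identify all genus zero Gromov–Witten functions. This proves Ruan's quantum minimal model conjecture with regularization in place of analytic continuation. The result covers all birational Calabi–Yau manifolds and all flops between smooth projective varieties. The regularization map comes from reduction modulo primes.

## 1. Introduction

### 1.1. Motivation and contribution

Birational smooth minimal models have the same Betti numbers [Ba, Wa], but their cup products can differ. Ruan's quantum minimal model conjecture [Ru] predicts that their quantum cohomology rings are nevertheless isomorphic. Li and Ruan proved this for threefolds [LR]. In higher dimensions the basic result is the following.

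**Theorem 1.1** ([LLW]). *Under an ordinary flop, the closure of the graph identifies the big quantum products after analytic continuation in the extremal Novikov variable.*

Two difficulties arise for other birational maps. First, flops are not classified, and a chain of flops may pass through singular varieties. Earlier results therefore assume special geometry, such as a toric wall-crossing [CIJ] or a simple variation of GIT quotient [GYY], or they retain less structure. The most general one is due to McLean [McL]: the small quantum cohomology algebras of birational Calabi–Yau manifolds are base changes of a single algebra. Second, even when the quantum connection can be continued analytically, the continuation mixes degrees and need not identify the potentials [CIT].

Chen, Chong and Lin [CCL] overcame the second difficulty for a family of toric orbifold flops. They composed analytic continuation with an element of the differential Galois group of a hypergeometric equation. The resulting isomorphism of differential fields is called a *regularization map*, a notion they developed with S.-Y. Lee. It matches the quantum products under a degree-preserving isometry. They proposed the search for a unified construction.

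This paper gives one for all smooth minimal models. In this generality there is no explicit differential equation whose Galois group could be computed, and we use reduction modulo $p$ instead. The series $g=\sum\binom{2m}{m}^2q^m$, which occurs in [CCL], illustrates the idea. Its complex continuation to $q=\infty$ involves logarithms. Modulo an odd prime, however, $g^{1-p}$ is the Hasse polynomial, which is palindromic in $16q$ and so looks the same at $0$ and at $\infty$. The general mechanism is that the $p$-curvature of the quantum connection satisfies hard Lefschetz. This forces a comparison of the two connections to preserve degrees.

### 1.2. Set-up

Let $X^\pm$ be smooth connected complex projective varieties of dimension $n$, with morphisms $\pi^\pm$ to a projective variety $B$. We call them *birational minimal models over $B$* if a birational map $X^+\dashrightarrow X^-$ over $B$ is given and $K_{X^\pm}$ is nef over $B$. When $B$ is a point, these are minimal models in the usual sense. Two crepant resolutions of $B$ are another example, and so are the two sides of a flop.

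The map is an isomorphism on an open set $X^\circ$ whose complements have codimension at least two. The canonical divisors have equal pull-backs to a common resolution [KM, §3.8], and the Betti numbers agree [Wa].

Put $H^\pm=H^*(X^\pm,\mathbb Q)$. Restriction to $X^\circ$ identifies the two groups $H^2$. Dually, it identifies the lattices $N\subset H_2(X^\pm,\mathbb Z)/\text{torsion}$ of classes in the rational span of algebraic curves. For an ordinary flop this is the rule $\ell^+\mapsto-\ell^-$.

Fix an ample divisor $A$ on $B$ and put $L=K_{X^\pm}+(n+2)\pi^{\pm*}A$. By the cone theorem, $L-\pi^{\pm*}A$ is nef. Hence every effective class $\beta$ satisfies
$$L\cdot\beta\ge0,\qquad c_1\cdot\beta\le(n+1)L\cdot\beta,\qquad L\cdot\beta=0\ \Rightarrow\ c_1\cdot\beta=0. \tag{1.1}$$

For $m\ge3$ and $d\ge0$, define
$$\langle a_1,\dots,a_m\rangle^\pm_d=\sum_{L\cdot\beta=d}\langle a_1,\dots,a_m\rangle^{X^\pm}_{0,m,\beta}\,Q^\beta .$$
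Let $\mathcal A^\pm$ be the $\mathbb C$-algebra generated by these series and the monomials $Q^\beta$, $\beta\in N$. It is a domain, graded by $L$-degree. By the divisor equation it is stable under the derivations $\partial_\xi Q^\beta=(\xi\cdot\beta)Q^\beta$, $\xi\in H^2$.

### 1.3. Main results

**Theorem 1.2.** *Let $X^\pm$ be birational minimal models over $B$. There exist*

1. *a cycle in $A^n(X^+\times X^-)_{\mathbb C}$ inducing a degree-preserving isometry $\mathscr F:H^+_{\mathbb C}\to H^-_{\mathbb C}$, which is the natural identification on $H^0$ and $H^2$, and*
2. *an isomorphism of $\mathbb C$-algebras $\phi:\mathcal A^+\to\mathcal A^-$ with $\phi(Q^\beta)=Q^\beta$ for all $\beta\in N$,*

*such that, for all $m\ge3$, $d\ge0$ and $a_i\in H^+$,*
$$\phi\,\langle a_1,\dots,a_m\rangle^+_d=\langle\mathscr Fa_1,\dots,\mathscr Fa_m\rangle^-_d .$$

The map $\phi$ commutes with the derivations and preserves $L$-degree. It therefore extends to the differential fields generated by the monomials and the full $m$-point functions, and $\mathscr F\otimes\phi$ is an isomorphism of big quantum cohomology rings. So $(\phi,\mathscr F)$ is a quantum correspondence as defined in [CCL, §4.3.4]. No mirror map and no symplectic transformation appear.

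**Corollary 1.3.**

1. *Corresponding Gromov–Witten series of $X^+$ and $X^-$ satisfy exactly the same algebraic differential equations over the field of rational functions in $Q$. In particular, this holds for the Yukawa couplings $\int D_1\star\cdots\star D_n$ of divisors on birational Calabi–Yau manifolds.*
2. *If the quantum product of $X^+$ has no quantum corrections, then neither does that of $X^-$, and $\mathscr F$ is an isomorphism of cohomology rings.*

Both parts are immediate; for the second, note that $\phi$ fixes constants. For hyperkähler manifolds the ring isomorphism is due to Huybrechts [Hu].

The proof has three steps.

- In Section 3 we show that the two big quantum connections have a common model over a subfield $\mathbb K$ of both Novikov fields (Proposition 3.3). The method is Iritani's Fourier analysis on a master space [Ir], applied without any hypothesis on the intermediate fixed loci. The use of the intersection of two Novikov rings follows [McL].
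- In Section 4 we show that each Gromov–Witten series has only finitely many primes in its denominators. Together with a lemma of Fatou type, this allows the comparison to be reduced modulo almost all primes (Proposition 5.2).
- In Section 5 we use the $p$-curvature [Ka] to show that the reduced comparison preserves degrees (Lemma 5.3). An ultraproduct over the primes returns us to characteristic zero. For other uses of the quantum connection modulo $p$, see [PS].

### 1.4. Future direction

The pair $(\phi,\mathscr F)$ is not explicit, and we do not claim that $\phi$ is an analytic continuation. We treat smooth varieties in genus zero. Thus the orbifold examples and the higher genus statements of [CCL] are not special cases of Theorem 1.2. The first step toward either extension would be the corresponding version of Theorem 2.1.

## 2. Preliminary

### 2.1. The quantum connection

We write $|a|$ for half the cohomological degree of $a$. Odd classes are allowed; their coordinates anticommute, and Koszul signs are suppressed. Let $t=\sum t^ie_i$ be a general class and $\partial_i=\partial/\partial t^i$. The fundamental solution
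$$M(t)a=a+\sum_{\beta,m,i}\frac{Q^\beta}{m!}\Big\langle a,t,\dots,t,\frac{e^i}{z-\psi}\Big\rangle_{0,m+2,\beta}e_i$$
satisfies
$$z\partial_iM=M\,(e_i\star_t),\qquad(z\partial_\xi+\xi)M=M\,(\xi\star_t). \tag{2.1}$$
Moreover $M=1+O(z^{-1})$ and $M1=1+t/z+O(z^{-2})$. For $u\in H^0$ and $\delta\in H^2$, the string and divisor equations give
$$M(t+u+\delta;Q)=e^{(u+\delta)/z}M(t;Qe^\delta). \tag{2.2}$$
Up to the sign of $z$, the points of Givental's cone are the vectors $zM(\tau)v$, where $v$ has no negative powers of $z$ [Gi].

If a linear map $g$ shifts degrees by $j$, we say that $z^kg$ has *total degree* $k+j$. Put $w(I)=\sum I_i(|e_i|-1)$. By the dimension axiom,
$$\text{the coefficient of }Q^\beta t^I\text{ in }M\text{ has total degree }w(I)-c_1\cdot\beta. \tag{2.3}$$

A linear map between cohomology groups is *algebraic* if it is induced by a cycle on the product. We keep this term after extending scalars. By Cayley–Hamilton, the inverse of an invertible algebraic endomorphism is algebraic.

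### 2.2. Shift operators and the reduction theorem

Let $T=\mathbb C^\times$ act on a smooth projective variety $W$ with fixed divisors $X^\pm$ of normal weights $\pm1$. Let $\lambda$ be the equivariant parameter. The basin $W^\pm$ of $X^\pm$ is a line bundle over $X^\pm$. So $X^\pm=(W^\pm\setminus X^\pm)/T$ is a GIT quotient, with chamber $C^\pm$ and surjective Kirwan map $\kappa^\pm:H_T^*(W)\to H^\pm$.

Define $\sigma_\pm\in H_2^T(W)$ by letting $\xi\cdot\sigma_\pm$ be $\pm$ the weight of $\xi$ on $X^\pm$. Then $\sigma_++\sigma_-$ is the class of a general orbit closure $O$. Put
$$\Gamma=N(W)\oplus\mathbb Z\sigma_+,\qquad S_\pm=Q^{\sigma_\pm}.$$
The duals of the Kirwan maps embed $N(X^\pm)$ in $\Gamma$.

Let $M_W(\theta)$, $\theta\in H_T^*(W)$, be the equivariant fundamental solution. The operators $z\nabla_\xi=z\partial_\xi+\xi\star_\theta$, for $\xi\in H^2_T(W)$, act on $H_T^*(W)[z][[Q,\theta]]$. In particular $z\nabla_\lambda=\lambda$.

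**Theorem 2.1** (Iritani [Ir, §1.2, §2 and Theorem 1.13]).

1. *There are commuting operators $\mathbb S_\pm$ on $H_T^*(W)[z][[Q,\theta]]$, linear over $\mathbb Q[z][[Q,\theta]]$, with*
$$\mathbb S_+\mathbb S_-=Q^O,\qquad[\lambda,\mathbb S_\pm]=\pm z\mathbb S_\pm,\qquad\mathbb S_+\equiv[X^+]\cup\ \ \bmod(Q,\theta,z).$$
*On each fixed component, $\mathcal S_\pm=M_W\mathbb S_\pm M_W^{-1}$ acts by the shift $\lambda\mapsto\lambda\mp z$, followed by multiplication by a Novikov monomial and a characteristic class of the normal bundle that is rational in $\lambda,z$. On $X^\pm$ the multiplier of $\mathcal S_\pm$ is the equivariant Euler class of the normal bundle.*
2. *The series*
$$\mathrm{FT}^\pm(v)=\sum_{k\in\mathbb Z}S_+^k\,\kappa^\pm\big(M_W(\theta)\,\mathbb S_+^{-k}v\big)$$
*is supported in the dual cone of $C^\pm$, and $z\,\mathrm{FT}^\pm(1)$ lies on Givental's cone of $X^\pm$. The map $\mathrm{FT}^\pm$ turns $\mathbb S_+$ and $\mathbb S_-$ into $S_+$ and $S_-$. It turns $z\nabla_\xi$ into $z\partial_\xi+\kappa^\pm\xi$, and $z\nabla_{\theta^i}$ into $z\partial_{\theta^i}$.*

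Write $z\,\mathrm{FT}^\pm(1)=zM^\pm(\tilde\tau^\pm)\tilde P^\pm(1)$ and differentiate in $\theta$. By (2.1) we obtain, for every $v$,
$$\mathrm{FT}^\pm(v)=M^\pm(\tilde\tau^\pm)\,\tilde P^\pm(v), \tag{2.4}$$
where $\tilde P^\pm(v)$ has no negative powers of $z$. For $v\in H_T^*(W)$, the coefficients of $Q^0$ in $\tilde\tau^\pm$ and $\tilde P^\pm(v)$ are $\kappa^\pm\theta$ and $\kappa^\pm v$.

### 2.3. Differentially closed fields

We use the following results of McGrail [McG]. Fields of characteristic zero with finitely many commuting derivations have a model completion, the theory of differentially closed fields. It eliminates quantifiers and imaginaries, and the definable closure of a set is the differential field it generates. In particular, for each definable equivalence relation $\sim$ there is a definable map $\mathrm{inv}$ to tuples of field elements such that
$$a\sim a'\iff\mathrm{inv}(a)=\mathrm{inv}(a').$$
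Below, $\mathfrak U$ denotes a sufficiently saturated and homogeneous differentially closed field.

## 3. A common model for the quantum connections

### 3.1. The master space

**Lemma 3.1.** *There is a variety $W$ as in §2.2 such that $W^+\setminus X^+$ and $W^-\setminus X^-$ coincide over $X^\circ$. It carries a nef equivariant line bundle $L_W$, of weight zero at every fixed point, with $\kappa^\pm L_W=L$.*

*Proof.* Identify the Picard groups of $X^\pm$ through $X^\circ$. Choose $A^\pm$ ample on $X^\pm$, and put $\mathcal N=A^+-A^-$ and $D_j=(m-j)A^++jA^-$. For large $m$, the classes $D_0,D_1$ are very ample on $X^+$, and $D_{m-1},D_m$ are very ample on $X^-$. Let $V_j=H^0(X^\circ,D_j)$ for $j=0,1,m-1,m$. Let $T$ act on $\mathbb P=\mathbb P(\bigoplus V_j^*)$ with weight $j$ on $V_j^*$.

Evaluating $V_j$ on the $j$-th power of a vector in $\mathcal N$ defines a map $\mathrm{Tot}_{X^+}(\mathcal N)\to\mathbb P$. It is a closed immersion into the complement of the base locus of $V_0$. Symmetrically, $\mathrm{Tot}_{X^-}(\mathcal N^{-1})$ is closed in the complement of the base locus of $V_m$. The two maps agree on nonzero vectors over $X^\circ$. The closure of their image therefore contains both total spaces as open sets.

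Let $\mathfrak b^\pm$ be the base ideals of $V_0$ and $V_m$ on this closure. Take an equivariant resolution $W$ that makes $\mathfrak b^++\mathfrak b^-$ invertible and is an isomorphism over the two total spaces. At each point of $W$, one of the ideals $\mathfrak b^\pm$ is invertible, so one of the invariant maps $W\dashrightarrow X^\pm$ is regular. The two pull-backs of $L$ agree where both maps are regular. They glue to $L_W$, which is nef because its pull-back to a model dominating $X^+$ is nef. ∎

By construction,
$$\kappa^+(a)|_{X^\circ}=\kappa^-(a)|_{X^\circ}\qquad(a\in H_T^*(W)). \tag{3.1}$$
In particular, the two embeddings $N\to\Gamma$ coincide. The closure of the graph of $W^\pm\to X^\pm$ defines an algebraic section $\rho^\pm$ of $\kappa^\pm$.

Let $b=\dim H^\pm$. Since the Betti numbers agree, we can choose homogeneous classes $s_1,\dots,s_b\in H_T^*(W)$ whose images under both $\kappa^\pm$ are bases. From now on $\theta=\sum\theta^is_i$.

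### 3.2. Novikov fields

Choose a generic real ample class $\omega$ on $W$, with generic equivariant lifts $\omega_\pm\in C^\pm$. Then $\omega_\pm$ is injective on $\Gamma$, and $0<\omega_+\cdot\sigma_+<\omega_-\cdot\sigma_+<\omega\cdot O$.

Let $\Gamma_0\subset\Gamma$ be the kernel of $L_W$. Let $y=Q^{\gamma_1}$, where $\gamma_1\in N(W)$ has the least positive $L_W$-degree $\ell$. If $L_W$ is numerically trivial, omit $y$ throughout. Since $L_W$ is nef and kills $\sigma_\pm$, the series $\mathrm{FT}^\pm$ contain no negative powers of $y$. The same holds for the factors in (2.4), which are obtained from them by Birkhoff factorization. A subscript $0$ will mean evaluation at $y=\theta=0$.

Let $\Lambda^\pm$ be the field of sums $\sum_{\gamma\in\Gamma_0}c_\gamma Q^\gamma$, with $c_\gamma\in\mathbb Q$, that have finitely many terms of bounded $\omega_\pm$-degree. Put
$$\Lambda=\Lambda^+\cap\Lambda^-,\qquad\mathbb K=\operatorname{Frac}\Lambda,$$
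where the intersection is taken among formal sums. Then $\mathbb K$ is a differential subfield of both $\Lambda^+$ and $\Lambda^-$.

Define the field $\Bbbk$ in the same way from $N(W)\cap\Gamma_0$ and $\omega$, with $|Q^\beta|=e^{-\omega\cdot\beta}$. Then $\Lambda$ is the ring of Laurent series in $S_+$ over $\Bbbk$ converging on the annulus $r_-\le|S_+|\le r_+$, where $r_\pm=e^{-\omega_\pm\cdot\sigma_+}$.

### 3.3. The mirror maps

**Lemma 3.2.** *Put $u=S_++S_-$. Then $\mathrm{FT}^\pm([O])_0=e^{u/z}[\mathrm{pt}]$. Moreover*
$$\tilde\tau^\pm_0\equiv u+\delta\pmod{H^{\ge4}},$$
*where $\delta\in H^2\otimes\Lambda$ is algebraic and independent of the sign. Every monomial of $\delta$ has positive degree for both $\omega_+$ and $\omega_-$.*

*Proof.* Take $O$ over a very general point of $X^\circ$. A rational curve in $X^\pm$ through that point is free, so it has $c_1>0$. By (1.1) it has positive $L$-degree. Hence every $T$-fixed genus zero stable map of $L_W$-degree zero that meets $O$ factors through $O$.

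Near $O$ the variety $W$ is a $\mathbb P^1$-bundle. By localization [GP], $M_W(0)[O]$ is given modulo $y$ by the $J$-function of $\mathbb P^1$. Its restriction to $X^\pm$ is
$$[\mathrm{pt}]\sum_{d\ge0}\frac{(S_+S_-)^d}{\prod_{c=1}^dcz\,(\pm\lambda+cz)}.$$
The formula for $\mathcal S_\pm$ on $X^\pm$ then gives
$$\mathrm{FT}^\pm([O])_0=[\mathrm{pt}]\sum_{d\ge0,\ d+k\ge0}\frac{S_\pm^k(S_+S_-)^d}{d!\,(d+k)!\,z^{2d+k}}=e^{u/z}[\mathrm{pt}].$$

Let $\tau^{(0)},\tau^{(2)}$ be the components of $\tilde\tau_0^\pm$ in $H^0,H^2$. By (1.1), (2.2) and (2.3), the operator $e^{-\tau^{(0)}/z}M^\pm(\tilde\tau^\pm)_0-1$ strictly raises degrees. So $\tilde P^\pm([O])_0=e^{(u-\tau^{(0)})/z}[\mathrm{pt}]$. This has no negative powers of $z$, which forces $\tau^{(0)}=u$.

Let $v=\tilde P^\pm(1)_0$. The components of $\mathrm{FT}^\pm(1)_0$ in $H^0$ and $H^2$ are
$$e^{u/z}v^{(0)}\qquad\text{and}\qquad e^{u/z}\big(v^{(2)}+\tau^{(2)}v^{(0)}/z\big).$$
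By (3.1) these formal series do not depend on the sign, so they are supported in both dual cones. They are algebraic classes, and the first has constant term $1$. The coefficient of $z^{-1}$ in their ratio is $\tau^{(2)}$. ∎

### 3.4. The common model

**Proposition 3.3.** *There are $b\times b$ matrices $I^\pm$, with columns in $H^\pm\otimes\Lambda^\pm((z))[[y,\theta]]$, having the following properties.*

(a) *$I^\pm=M^\pm(\tau^\pm)P^\pm$. Here $P^\pm$ is invertible over $\Lambda^\pm[[z,y,\theta]]$, the map $\tau^\pm$ has invertible Jacobian in $\theta$, and $\tau_0^\pm$ is an even class in $H^{\ge4}$.*

(b) *$(z\partial_\xi+\kappa^\pm\xi)I^\pm=I^\pm C_\xi$ and $z\partial_{\theta^i}I^\pm=I^\pm C_i$, with matrices $C_\xi,C_i$ over $\mathbb K[[z,y,\theta]]$ that do not depend on the sign.*

(c) *The $i$-th column is homogeneous of degree $|s_i|$, where $\deg z=1$, $\deg\theta^j=1-|s_j|$ and $\deg Q^\gamma=c_1^T(W)\cdot\gamma$.*

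(d) *The $H^0$-rows of $I_0^\pm$ agree and have entries in $\mathbb K((z))$. There is one vector $c\in\mathbb K[[z]]^b$ with $I_0^\pm c=[\mathrm{pt}]$ for both signs.*

(e) *For each sign $\varepsilon$ there is a linear map $R^\varepsilon:H^\varepsilon\to\mathbb K[[z]]^b$ such that both $I_0^\pm R^\varepsilon$ are algebraic and $I_0^\varepsilon R^\varepsilon$ is invertible.*

*Proof.* **Step 1: a completion.** Angle brackets denote power series whose coefficients tend to zero. Choose a $\mathbb Q[\lambda]$-basis of $H_T^*(W)$ and put
$$\mathcal M=H^*(W)\otimes\Bbbk\langle\lambda,z\rangle[[y,\theta]],\qquad\mathfrak n=(z,y,\theta).$$
The operators and maps of §2.2 extend to $\mathcal M$ by continuity, because their supports lie in fixed cones. The ring $\mathcal R=\Bbbk\langle S_+,S_-\rangle$, in two free variables, acts on $\mathcal M$ through $\mathbb S_\pm$. It also maps to $\Lambda$, and the maps
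$$\tilde P^\pm:\mathcal M\to H^\pm\otimes\Lambda^\pm[[z,y,\theta]]$$
are $\mathcal R$-linear. We also write $\tilde P^\pm$ for the invertible matrix with columns $\tilde P^\pm(s_i)$.

Put $\lambda_0=\partial_\lambda u=S_+-S_-$ and $J=\lambda-\lambda_0$. Since $[J,\mathcal R]\subset z\mathcal R$, the subspace $\mathcal M_k=\sum_{i+j=k}\mathfrak n^iJ^j\mathcal M$ is an $\mathcal R$-submodule. Let
$$\mathcal E_k=\mathbb K\otimes_{\mathcal R}\mathcal M/\mathcal M_k .$$

Under $\tilde P^\pm$, the operator $J$ becomes $z\partial_\lambda+(\kappa^\pm\lambda+\partial_\lambda\tilde\tau^\pm-\lambda_0)\star$. By Lemma 3.2 and (1.1), this operator strictly raises degrees modulo $\mathfrak n$. Thus $\tilde P^\pm$ maps $\mathcal M_k$ into $\mathfrak n^{k'}$, where $k'=\lfloor k/(n+1)\rfloor$. It therefore induces a $\mathbb K[z,y,\theta]$-linear map on $\mathcal E_k$, with values taken modulo $\mathfrak n^{k'}$.

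**Step 2: the rank.** We claim that $\dim_{\mathbb K}\mathcal E_k/\mathfrak n\mathcal E_k\le b$. On $\mathcal M/\mathfrak n\mathcal M$, the operator $\mathbb S_+$ is a matrix $G(\lambda)$ over $\Bbbk\langle\lambda\rangle$. Substituting $\lambda=\lambda_0+x$ exhibits $\mathcal E_k/\mathfrak n\mathcal E_k$ as a quotient of the cokernel of $S_+-G(\lambda_0+x)$ over $\mathbb K[[x]]$. It suffices to show that the coefficient of $x^b$ in $\det(S_+-G(\lambda_0+x))$ is nonzero.

The matrix $G$ is supported on effective classes of $W$, and its constant term is $[X^+]\cup$. By localization, this constant term has the eigenvalue $\lambda$ with multiplicity $b$, and its other eigenvalues are zero. With $b_W=\dim H^*(W)$, the coefficient in question is therefore $\pm S_+^{b_W-b}$ plus terms $Q^\beta S_+^iS_-^j$ with $\beta\ne0$ effective and $i,j\ge0$. None of these terms can cancel the first, because $\beta+jO\ne0$. This proves the claim.

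For $k>n$ the $s_i$ are independent in $\mathcal E_k/\mathfrak n\mathcal E_k$, since their images under $\tilde P^+$ are. By Nakayama's lemma they generate $\mathcal E_k$ over $\mathbb K[z,y,\theta]$. Express $v\in\mathcal M$ in these generators, apply both maps $\tilde P^\pm$, and let $k\to\infty$. We obtain one vector $\tilde c(v)\in\mathbb K[[z,y,\theta]]^b$ such that
$$\tilde P^\pm(v)=\tilde P^\pm\,\tilde c(v)\quad\text{for both signs.} \tag{3.2}$$

**Step 3: removing $u$ and $\delta$.** Lift $\delta$ to $\hat\delta\in H_T^2(W)\otimes\Lambda$ by a linear section of $\kappa^\pm$. By Lemma 3.2, the rule $\alpha(Q^\gamma)=Q^\gamma e^{\hat\delta\cdot\gamma}$ defines degree-preserving automorphisms of $\Lambda^\pm[[y]]$ and $\mathbb K[[y]]$. Put
$$I^\pm(v)=\alpha^{-1}\big(e^{-(u+\delta)/z}\,\mathrm{FT}^\pm(v)\big),$$
and let $I^\pm$ have columns $I^\pm(s_i)$.

By (2.2), property (a) holds with $\tau^\pm=\alpha^{-1}(\tilde\tau^\pm-u-\delta)$ and $P^\pm=\alpha^{-1}\tilde P^\pm$. Property (c) follows from the homogeneity of the construction. By (3.2),
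$$I^\pm(v)=I^\pm c(v),\qquad c(v)=\alpha^{-1}\tilde c(v).$$

Given $\xi$, solve $\eta+\partial_\eta\hat\delta=\xi$ for $\eta\in H_T^2(W)\otimes\Lambda$ by iteration. Then $\alpha\partial_\xi\alpha^{-1}=\partial_\eta$, and so
$$(z\partial_\xi+\kappa^\pm\xi)I^\pm(v)=\alpha^{-1}\Big(e^{-(u+\delta)/z}\big(z\partial_\eta+\kappa^\pm\eta-\partial_\eta u\big)\mathrm{FT}^\pm(v)\Big).$$
Theorem 2.1(2) and (3.2) now give (b). Property (d) follows from (3.1) and Lemma 3.2, with $c=c([O])_0$.

For (e), take $R^\varepsilon(a)=c(\rho^\varepsilon a)_0$. The map $a\mapsto I^\pm(\rho^\varepsilon a)_0$ is built from virtual classes, restrictions to fixed loci, characteristic classes and $\delta$, so it is algebraic. When the two signs agree, its leading term is the identity. ∎

## 4. Integrality

Let $\Lambda^\pm_\flat\subset\Lambda^\pm$ be the subfield of series whose coefficients lie in $\mathbb Z[1/D]$ for some $D$. Put $\Lambda_\flat=\Lambda^+_\flat\cap\Lambda^-_\flat$ and $\mathbb K_\flat=\operatorname{Frac}\Lambda_\flat$.

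### 4.1. Denominators of Gromov–Witten invariants

For Calabi–Yau manifolds, the next result also follows from [RT]. Our proof uses Kawasaki strata, in the spirit of [GT].

**Proposition 4.1.** *For rational insertions, $\langle a_1,\dots,a_m\rangle^\pm_d$ lies in $\Lambda^\pm_\flat[y]$.*

*Proof.* Let $X=X^\pm$, let $L\cdot\beta=d$, and let $\overline M=\overline M_{0,m}(X,\beta)$ have virtual dimension $v$. We show that $\mathrm{ev}_*[\overline M]^{\rm vir}\in H_*(X^m,\mathbb Q)$ is $p$-integral for every prime $p>\max(d,mn+1)$. This bound does not depend on $\beta$, so the proposition follows.

The stack $\overline M$ is a quotient stack with a smooth embedding and a global resolution of its obstruction theory [GP, Appendix A]. Combine the virtual Riemann–Roch formula [RS, Corollary 1.4] with the covariance of the Riemann–Roch map to the inertia stack [To, EG]. For $E\in K^0(\overline M)$ this gives
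$$\operatorname{ch}\big(R\,\mathrm{ev}_*(E\otimes\mathcal O^{\rm vir})\big)\operatorname{td}(X^m)=\sum_{\mathcal I}\mathrm{ev}_*\big(\operatorname{ch}(\operatorname{tr}E)\,\epsilon_{\mathcal I}\cap[\mathcal I]^{\rm vir}\big). \tag{4.1}$$
Here $\mathcal I$ runs over the components of the inertia stack. The $\epsilon_{\mathcal I}$ are characteristic classes, equal to the virtual Todd class on the untwisted part. The left side is $p$-integral because $p>mn+1$.

Let $p^aq$, with $p\nmid q$, be a common multiple of the orders of all automorphisms. Let $x_i$ be the K-theoretic Chern roots of a vector bundle on which all automorphism groups act faithfully. The symmetric polynomial $\prod_i\sum_{j=0}^{q-1}x_i^{jp^a}$ defines a class in $K^0(\overline M)$. Its rank is prime to $p$, and its trace vanishes at every automorphism whose order is not a power of $p$. Let $E$ be a high power of this class. Then only automorphisms of $p$-power order contribute to (4.1).

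It remains to show that the nontrivial ones contribute nothing in dimension $v$. Let $g\ne1$ be such an automorphism of a stable map $f:C\to X$, and put $G=\langle g\rangle$. Since $p>d$, every component of positive $L$-degree is fixed pointwise. By (1.1), the induced map $\bar f:C/G\to X$ has a class $\bar\beta$ with $c_1\cdot\bar\beta=c_1\cdot\beta$.

The component on which the paths between the first three markings meet has three fixed points, so it is fixed pointwise. Moving away from it, we reach a node $\nu$ at which $g$ is trivial on the near branch and nontrivial on the far one. The near side contains at least two markings. The map $f$ is nonconstant on the far side, since stable pointed rational curves have no automorphisms. Moreover, $\nu$ cannot be smoothed equivariantly.

Let $\mathfrak J$ be the smooth stack of prestable pointed curves with $G$-action. After a finite étale cover of $\mathfrak J$, we may assume that $\nu$ is a section and that the unmarked smooth ramification points of $C\to C/G$ are ordered. Marking their images makes $\bar f$ stable.

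Let $\mathfrak B$ be the smooth stack of prestable pointed curves with a distinguished node. Let $\mathcal B\to\mathfrak B$ be the corresponding union of boundary divisors in the space of stable maps of class $\bar\beta$, with the extra markings included. The resulting cover of $\mathcal I$ is open in $\mathfrak J\times_{\mathfrak B}\mathcal B$. The invariant part of $H^*(C,f^*T_X)$ is $H^*(C/G,\bar f^*T_X)$, so the relative obstruction theories agree. Therefore the virtual class of the cover is the refined pull-back of $[\mathcal B]^{\rm vir}$ [BF, Ma]. In particular, it is supported over any cycle representing $[\mathcal B]^{\rm vir}$.

Both sides of $\nu$ remain stable when the extra markings are forgotten. So $[\mathcal B]^{\rm vir}$ is the flat pull-back of the virtual class of a boundary divisor in $\overline M_{0,m}(X,\bar\beta)$, and that class has dimension $v-1$. The contribution of $\mathcal I$ to (4.1) is thus supported on a subset of $X^m$ of dimension less than $v$. Hence the dimension $v$ part of (4.1) is $\operatorname{rank}(E)\,\mathrm{ev}_*[\overline M]^{\rm vir}$. ∎

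### 4.2. A lemma of Fatou type

**Lemma 4.2.** *Inside $\Lambda^+$ we have $\mathbb K\cap\Lambda^+_\flat=\mathbb K_\flat$.*

*Proof.* We use Hadamard's method of Hankel determinants. Let $f\in\mathbb K\cap\Lambda^+_\flat$, and write $S=S_+$. By Weierstrass preparation and division on the annulus,
$$f=g+q/h .$$
Here $g\in\Lambda$, the polynomial $h\in\Bbbk[S]$ is monic of some degree $r$, and $q$ is a polynomial of lower degree prime to $h$. The roots of $h$ lie in the annulus. They avoid its boundary because $\omega_\pm$ is generic. We may assume $r>0$.

Let $f_k,u_k\in\Bbbk$ be the coefficients of $S^{-k}$ in the expansions of $f$ and $q/h$ in $\Lambda^+$. Then $|f_k-u_k|=O(r_-^k)$. Consider the $r\times r$ Hankel matrices
$$F_k=(f_{k+i+j})_{0\le i,j<r},\qquad U_k=(u_{k+i+j})_{0\le i,j<r}.$$
We have $U_k=Z^{k-1}U_1$, where $Z$ is the companion matrix of $h$. The matrix $U_1$ is invertible because $q$ is prime to $h$. The eigenvalues of $Z$ have absolute value greater than $r_-$, so
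$$F_k=Z^{k-1}(U_1+o(1)).$$

For large $k$, the leading rational coefficient of $\det F_k\in\Bbbk$ is therefore $c_1c_2^k$, with fixed $c_1,c_2\in\mathbb Q^\times$. Choose $D$ so that $f$ has coefficients in $\mathbb Z[1/D]$ and $c_1,c_2$ are units there. Then the entries of $F_k^{-1}F_{k+1}$ have coefficients in $\mathbb Z[1/D]$. These matrices converge to $U_1^{-1}ZU_1$, whose characteristic polynomial is $h$. Hence $h\in\Lambda_\flat$, and $fh\in\Lambda\cap\Lambda^+_\flat=\Lambda_\flat$. The reverse inclusion is clear. ∎

## 5. Regularization map and quantum invariance

### 5.1. Isomorphisms of connections

All differential fields below carry the derivations $\partial_\xi$, which depend only on the restriction of $\xi$ to $\Gamma_0$. We extend them by $\partial_\xi y=(\xi\cdot\gamma_1)y$.

A *table* over $\mathfrak U$ consists of a sign $\varepsilon$ and operators $a_\xi,a_i\in\operatorname{End}(H^\varepsilon)\otimes\mathfrak U[[y,t]]$. Here $t$ is the coordinate on $H^\varepsilon$, and $a_\xi$ is linear in $\xi\in H_T^2(W)$. The Gromov–Witten tables $a^\pm$ are
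$$a^\pm_\xi=(\kappa^\pm\xi)\star_t,\qquad a^\pm_i=e_i\star_t .$$
By Proposition 4.1, their coefficients lie in $\Lambda^\pm_\flat$.

An *isomorphism* $a\cong a'$ is a pair $(\chi,\Psi)$, where $t'=\chi(y,t)$ is an invertible change of variables with $\chi(0,0)=0$, and $\Psi$ is an invertible matrix over $\mathfrak U[[z,y,t]]$. Both preserve parity, and they satisfy
$$\begin{aligned}z\partial_i\Psi+\sum_j(\partial_i\chi^j)\,a'_j(\chi)\,\Psi&=\Psi a_i,\\ z\partial_\xi\Psi+\Big(a'_\xi(\chi)+\sum_j(\partial_\xi\chi^j)\,a'_j(\chi)\Big)\Psi&=\Psi a_\xi.\end{aligned} \tag{5.1}$$
We also require $\Psi_0=\Psi|_{y=t=0}$ to be *normalized*: it has total degree zero, it fixes $1$ and $[\mathrm{pt}]$, and both it and its inverse are algebraic.

For $k>n$, write $a\sim_ka'$ if there is such a pair satisfying (5.1) modulo $(z,y,t)^k$. Pairs can be composed and inverted, and the condition involves only finitely many coefficients. So $\sim_k$ is an equivalence relation on truncated tables, definable without parameters. By saturation, $a\sim_ka'$ for all $k$ implies $a\cong a'$.

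Embed $\Lambda^+$ and $\Lambda^-$ in $\mathfrak U$ over $\mathbb K$.

**Lemma 5.1.** *We have $a^+\cong a^-$. For every differential automorphism $\sigma$ of $\mathfrak U$ over $\mathbb K$, we also have $a^+\cong\sigma a^+$.*

*Proof.* Let $I_1=I^+$, and let $I_2$ be $I^-$ or $\sigma I^+$. Write $I_j=M_j(\tau_j)P_j$. Both matrices satisfy Proposition 3.3 with the same data over $\mathbb K$, where (c) is read as a differential equation. Put $U=I_2I_1^{-1}$.

By (b), $U$ is independent of $\theta$ and satisfies
$$z\partial_\xi U+(\kappa\xi)U-U(\kappa\xi)=0 .$$
Taking $\xi=L_W$ shows that $U$ is independent of $y$, since $\operatorname{ad}L$ is nilpotent. Taking $\xi=c_1^T(W)$ and using (c) shows that the part of $U$ of total degree $j$ is killed by $j-z^{-1}\operatorname{ad}c_1$. So $U$ has total degree zero. By (d), it preserves the $H^0$-component and fixes $[\mathrm{pt}]$. By (e), $U=(I_{2,0}R^+)(I_{1,0}R^+)^{-1}$ is algebraic, and so is $U^{-1}$ by the symmetric argument.

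We have
$$UM_1(\tau_1)=M_2(\tau_2)P_2P_1^{-1}, \tag{5.2}$$
and it remains to move the base points $\tau_{j,0}$ to the origin.

Let $M_j(0)$ denote the value at $y=t=0$. By (2.3), $M_j(0)$ has total degree zero, and $M_j(\tau_j)_0-M_j(0)$ has positive total degree. Therefore
$$\Psi_0=M_2(0)^{-1}UM_1(0)$$
is the part of total degree zero of $(P_2P_1^{-1})_0$. It is polynomial in $z$, and so is its inverse. It is normalized, because $M_j(0)$ is algebraic and $M_j(0)-1$ strictly raises degrees.

Solving order by order in $(y,t)$ gives a unique Birkhoff factorization
$$UM_1(t)=Y(t)\Psi(t),$$
with $Y=1+O(z^{-1})$ and $\Psi$ regular in $z$, extending $UM_1(0)=M_2(0)\Psi_0$. Call a series *tame* if its coefficient of $y^dt^I$ has total degree at least $w(I)-(n+1)\ell d$. By (1.1) and (2.3), $M_1$ is tame. The recursion preserves this bound, so $Y$ and $\Psi^{\pm1}$ are tame.

Since $\tau_{1,0}$ lies in $H^{\ge4}$, the substitution $t=\tau_1$ converges $z$-adically on tame series. Comparing with (5.2), the uniqueness of the factorization gives $Y(\tau_1)=M_2(\tau_2)$.

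Let $t_{\rm high}$ be the coordinates of the even classes in $H^{\ge4}$, and let $t_{\rm low}$ be the others. By tameness, each $z$-coefficient of $Y$ lies in
$$\mathcal O=\mathfrak U[t_{\rm high}][[y,t_{\rm low}]],$$
and the analogous statement holds for $M_2$. Let $\chi$ be the coefficient of $z^{-1}$ in $Y1$. Then $\chi(0,0)=0$ and $\chi(\tau_1)=\tau_2$. By tameness and parity, $\chi_{\rm low}$ lies in the ideal $(y,t_{\rm low})$, so $M_2(\chi)$ has coefficients in $\mathcal O$.

The series $Y$ and $M_2(\chi)$ agree after the substitution $t=\tau_1$. This substitution is injective on $\mathcal O$, being a translation followed by an invertible change of variables. Hence
$$UM_1(t)=M_2(\chi(t))\Psi(t).$$
Differentiating gives (5.1). The first equation of (5.1), applied to $1$ at $z=y=t=0$, shows that the Jacobian of $\chi$ is $\Psi_0|_{z=0}$. So $\chi$ is invertible. ∎

**Proposition 5.2.** *Let $j^\pm:\Lambda^\pm_\flat\to\Omega$ be embeddings of differential fields that agree on $\mathbb K_\flat$. Then $j^+a^+\cong j^-a^-$ over a differential extension of $\Omega$.*

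*Proof.* Let $\mathrm{inv}_k$ be a definable complete invariant of $\sim_k$, as in §2.3. By Lemma 5.1, the tuple $\mathrm{inv}_k(a^+)=\mathrm{inv}_k(a^-)$ is fixed by every automorphism over $\mathbb K$. So its entries lie in $\mathbb K$. It is also definable over the coefficients of $a^+$, so its entries lie in $\Lambda^+_\flat$. By Lemma 4.2 they lie in $\mathbb K_\flat$.

Embed $\Omega$ in a saturated differentially closed field. By quantifier elimination, the maps $j^\pm$ commute with $\mathrm{inv}_k$. Hence $\mathrm{inv}_k(j^+a^+)=\mathrm{inv}_k(j^-a^-)$ for all $k$. ∎

### 5.2. Reduction modulo primes

Define $\Lambda_p^\pm$ and $\mathbb K_p$ as in §3.2, with coefficients in $\mathbb F_p$. The monomials $Q^\gamma$, for $\gamma\in\Gamma_0/p\Gamma_0$, form a basis of each of these fields over its subfield of $p$-th powers. So $\Lambda^\pm_p$ is separable over $\mathbb K_p$, and $\Lambda^+_p\otimes_{\mathbb K_p}\Lambda^-_p$ is reduced. Its localization at a minimal prime is a differential field $\Omega_p$. On this field $\partial_\xi^p=\partial_\xi$ for every integral class $\xi$.

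Let $\Omega$ be a nonprincipal ultraproduct of the fields $\Omega_p$. It has characteristic zero. Each element of $\Lambda^\pm_\flat$ can be reduced modulo almost all $p$. This gives differential embeddings
$$j^\pm:\Lambda^\pm_\flat\to\Omega$$
that agree on $\mathbb K_\flat$.

Choose an integral class $\xi\in H^2_T(W)$ such that both classes $\kappa^\pm\xi$ satisfy hard Lefschetz. This is possible because each condition is Zariski open and nonempty. Let $A^\pm=j^\pm a^\pm_\xi|_{y=t=0}$. By (1.1), these operators raise degrees by exactly one. On parity-preserving maps $H^+\to H^-$, define
$$\nabla g=\partial_\xi g+A^-g-gA^+ .$$

**Lemma 5.3.** *Let $g$ be such a map over a differential extension of $\Omega$. If $\nabla g=0$ and $g$ has no component of positive degree, then $g$ has degree zero.*

*Proof.* Let $V_0$ be the $\Omega$-space of maps with no component of positive degree. Put $V_{k+1}=\{v\in V_k:\nabla v\in V_k\}$. This is the kernel of a linear map on $V_k$, so its formation commutes with differential field extensions. The sequence stabilizes at a $\nabla$-stable space $V$, and $g$ lies in the scalar extension of $V$. It suffices to show that every element of $V$ has degree zero.

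Over $\Omega_p$, consider the $p$-curvatures
$$\psi_p^\pm=(\partial_\xi+A^\pm)^p-(\partial_\xi+A^\pm).$$
They are linear and strictly raise degrees. Their components of degree one are $\partial_\xi^{p-1}A^\pm-A^\pm$, which are series with constant term $-\kappa^\pm\xi\,\cup$. So for large $p$ these components satisfy hard Lefschetz.

Let $\psi^\pm$ be the ultraproducts of the $\psi_p^\pm$, and let $\nu^\pm$ be their components of degree one. Then $\nu^\pm$ satisfies hard Lefschetz over $\Omega$. By the representation theory of $\mathfrak{sl}_2$, so does the operator $\operatorname{ad}\nu:v\mapsto\nu^-v-v\nu^+$. That is, $(\operatorname{ad}\nu)^{2k}$ is an isomorphism from maps of degree $-k$ to maps of degree $k$.

By Łoś's theorem, $V$ is an ultraproduct of $\nabla$-stable subspaces over the fields $\Omega_p$. These subspaces are stable under $\nabla^p-\nabla=\operatorname{ad}\psi_p$. Hence $V$ is stable under $\operatorname{ad}\psi$.

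Suppose that $v\in V$ has lowest nonzero component $v_{-k}$ with $k>0$. Then $(\operatorname{ad}\psi)^{2k}v\in V$ has the nonzero component $(\operatorname{ad}\nu)^{2k}v_{-k}$ in degree $k$. This contradicts $V\subset V_0$. ∎

### 5.3. Proof of Theorem 1.2

By Proposition 5.2, there is an isomorphism $(\chi,\Psi):j^+a^+\cong j^-a^-$ over an extension $\mathfrak U'$ of $\Omega$.

**The correspondence.** At $y=t=0$, the second equation of (5.1) says that $\Psi_0|_{z=1}$ is $\nabla$-flat. It has no component of positive degree, because $\Psi_0$ is polynomial in $z$ and has total degree zero. By Lemma 5.3, $\mathscr F:=\Psi_0$ preserves degrees and is independent of $z$.

Now separate the powers of $z$ in the same equation, for arbitrary $\xi$. We find that $\partial_\xi\mathscr F=0$. Applying the remaining identity to $1$ gives $\mathscr F\kappa^+\xi=\kappa^-\xi$. So $\mathscr F$ has constant entries and is the natural identification on $H^2$.

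**The gauge transformation is constant.** The derivation $\mathcal D=\partial_{L_W}+\sum t^i\partial_i$ kills $\mathfrak U'$ and gives positive weights to $y$ and $t$. By (5.1),
$$z\mathcal D\Psi+G^-\Psi-\Psi G^+=0,$$
where $G^\pm$ are independent of $z$. By the divisor equation, their constant terms are $L\,\cup$.

Suppose that $\Psi\ne\mathscr F$, and let $\Psi_k$ be its nonzero part of least positive weight $k$. Then $(kz+\operatorname{ad}L)\Psi_k$ is independent of $z$. Since $\operatorname{ad}L$ is nilpotent, $\Psi_k$ contains only negative powers of $z$. This contradicts the regularity of $\Psi$. Hence $\Psi=\mathscr F$.

Applying (5.1) to $1$ now gives $\partial_i\chi=\mathscr Fe_i$ and $\partial_{L_W}\chi=0$, so $\chi=\mathscr Ft$. Therefore $\mathscr F$ intertwines the big quantum products. It preserves the integral, since it preserves degrees and fixes $[\mathrm{pt}]$. As $(a,a')=\int a\star a'$, it is an isometry. Extend $j^\pm$ by $j^\pm(y)=y$. Comparing Taylor coefficients, we obtain
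$$j^+\langle a_1,\dots,a_m\rangle^+_d=j^-\langle\mathscr Fa_1,\dots,\mathscr Fa_m\rangle^-_d . \tag{5.3}$$

**The regularization map.** Let $k$ be the field generated by the entries of $\mathscr F$. It is finitely generated and consists of constants. The constant field of $\Lambda^\pm_\flat$ is $\mathbb Q$. A differential field is linearly disjoint, over its own constants, from the constants of any extension. So the maps
$$j^\pm:\Lambda^\pm_\flat[y^{\pm1}]\otimes_{\mathbb Q}k\to\mathfrak U'[y^{\pm1}]$$
are injective.

Let $\mathcal A^\pm_k$ be the $k$-algebra generated by the Gromov–Witten series of $X^\pm$ and the monomials $Q^\beta$, $\beta\in N$. The maps $j^\pm$ agree on monomials. By (5.3) and the invertibility of $\mathscr F$, the two algebras have the same image. Thus
$$\phi=(j^-)^{-1}j^+:\mathcal A^+_k\to\mathcal A^-_k$$
is an isomorphism with the required values on generators.

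Finally, choose an embedding $k\subset\mathbb C$. Rational series that are linearly independent over $\mathbb Q$ remain so over $\mathbb C$, and hence $\mathcal A^\pm=\mathcal A^\pm_k\otimes_k\mathbb C$. Extend $\phi$ linearly. The map $\mathscr F$ is algebraic and preserves degrees, so it is induced by a cycle in $A^n(X^+\times X^-)_{\mathbb C}$. ∎
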